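\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1.0in]{geometry}
\usepackage{amssymb,enumitem,hyperref}
\numberwithin{equation}{section}

\newtheorem{thmletter}{Theorem}
\renewcommand{\thethmletter}{\Alph{thmletter}}
\newtheorem{corletter}[thmletter]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{remark}[thm]{Remark}

\newcommand{\bA}{\mathbb A}
\newcommand{\bD}{\mathbb D}
\newcommand{\bF}{\mathbb F}
\newcommand{\bN}{\mathbb N}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\FRP}{\mathrm{FRP}}
\newcommand{\Pol}{\mathrm{Pol}}
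\newcommand{\ad}{\mathrm{ad}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\RHom}{R\mathcal Hom}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}

\title[Six operations for $p$-torsion complexes]{Six operations and Verdier duality for $p$-torsion complexes in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G17, 14F20, 14F08}
\keywords{Six operations, Kato duality, flat and relatively perfect site, higher local fields}

\begin{document}

\begin{abstract}
We show that constructible $p$-torsion complexes in characteristic $p$ embed in a category of sheaves which has all six operations and satisfies Verdier duality. This category also contains coherent sheaves, logarithmic differential forms and Cartier crystals. It lives on an enlargement of Kato's flat and relatively perfect site, whose objects are families of algebras over Polish spaces.
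\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

If a prime $\ell$ is invertible on a variety $X$, then the category $D^b_c(X_{\et},\bF_\ell)$ is preserved by Grothendieck's six operations, and Verdier duality exchanges $f_*$, $f^*$ with $f_!$, $f^!$ \cite{Del77}. If $\ell$ is the characteristic $p$, only $f^*$, $f_!$ and $\otimes$ preserve constructibility. Already $H^1(\bA^1,\bF_p)$ is infinite dimensional.

Kato found that duality can be restored on the \emph{flat and relatively perfect site} $X_{\FRP}$ \cite{Kat86,Kat87}. The triangulated subcategory $D_0(X)\subset D(X_{\FRP},\bF_p)$ generated by coherent sheaves contains the constructible complexes, and it is self-dual under $\RHom(-,\omega_{X,\log})$, where $\omega_{X,\log}$ is the complex of Cartier invariants of the coherent dualizing complex. Recently, Baudin and R\"ulling described the duals of constructible complexes, which they call \emph{dual-constructible}. They proved that these form the derived category of Cartier crystals and are preserved by $f_*$ \cite{BR26}.

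Thus $D_0(X)$ contains two halves of a six-functor formalism, and duality exchanges them. However, $D_0(X)$ itself is preserved neither by direct images along open immersions nor by inverse images along closed immersions. As pointed out in \cite[\S4.1]{BR26}, the only evident functors on it are proper direct images and restrictions to open subsets.

The difficulty is that direct images produce infinite sums of coherent sheaves, while inverse images produce infinite products. Alternating the two, one meets objects like $k((y))((x))$, nested to any depth. One cannot simply add these to $D_0(X)$: under the continuum hypothesis, biduality fails for them on Kato's site (Remark~\ref{rem:CH}). We therefore enlarge the site to one we call $X_{\Pol}$. Its objects are sheaves of flat and relatively perfect algebras on zero-dimensional Polish spaces, and Kato's site is the case of a one-point space. An \emph{adelic complex} is a complex on $X_{\Pol}$ obtained from coherent sheaves by finitely many rounds of countable sums, countable products, shifts, extensions and direct summands (Definition~\ref{def:adelic}). The name refers to the higher ad\`eles of \cite{Bei80}. These complexes form a category $D_{\ad}(X)$.

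Our main result concerns separated schemes of finite type over a regular $F$-finite base.

\begin{thmletter}[Theorems~\ref{thm:biduality}, \ref{thm:hom}, \ref{thm:pullback}, \ref{thm:six} and \ref{thm:constructible}]\label{thmA}
The category $D_{\ad}(X)$ contains $D_0(X)$ as a full subcategory, and the following hold.
\begin{enumerate}
\item The functor $\bD=\RHom(-,\omega_{X,\log})$ preserves $D_{\ad}(X)$, and $\id\to\bD\circ\bD$ is an isomorphism on it.
\item Adelic complexes are preserved by $\RHom$, and by $f_*$ for every morphism $f$. These functors have left adjoints $\hot$ and $f^*$, and $f^*$ is symmetric monoidal for $\hot$.
\item Set $f_!=\bD f_*\bD$ and $f^!=\bD f^*\bD$. Then $f_!\cong f_*$ for proper $f$, and $f^!\cong f^*$ for open immersions. Base change, the projection formula and the localization triangles hold.
\item The embedding $D^b_c(X_{\et},\bF_p)\subset D_{\ad}(X)$ commutes with $f^*$, $f_!$ and tensor products. The functor $\bD$ carries it onto the dual-constructible complexes.
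\end{enumerate}
\end{thmletter}

A version with coefficients in $\bZ/p^n$ is given in Theorem~\ref{thm:pn}. The functors $f_*$ and $\RHom$ are the usual ones of sheaf theory, whereas $f^*$ and $\hot$ are the biduals of the usual ones. We do not claim that $f^!$ is a twist of $f^*$ for smooth $f$, and we do not discuss higher coherences.

The proof rests on the following result, which says that a morphism from a countable product to a discrete object only sees finitely many factors, also in the derived sense. It needs no set-theoretic hypothesis.

\begin{thmletter}[Theorem~\ref{thm:slender}, Lemma~\ref{lem:adelic-presented}]\label{thmB}
Let $P$ be an affine space over an affine open subset of the base. Let $G$ be a bounded below complex on $P_{\FRP}$ whose cohomology groups commute with filtered colimits of algebras, and let $M_0,M_1,\dots$ be adelic complexes on $P$ of a common level. Then on $P_{\Pol}$ we have
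\[\bigoplus_i\RHom(M_i,G)\xrightarrow{\ \cong\ }\RHom\Big(\prod_iM_i,G\Big).\]
\end{thmletter}

For a closed immersion $i$, the functor $i^*$ is a formal completion (Lemma~\ref{lem:completion}). Theorem~\ref{thmA} therefore gives a local duality theorem along any flag, with no hypothesis on the singularities.

\begin{corletter}[Corollary~\ref{cor:flags}]\label{corC}
Let $X_0\supset X_1\supset\dots\supset X_n\supset X_{n+1}=\emptyset$ be closed subschemes, let $h_a\colon X_a\setminus X_{a+1}\to X_0$ be the immersions, and set $\Psi=(h_n^*h_{n-1,*})\circ\dots\circ(h_1^*h_{0,*})$. Then $\bD\Psi\cong\Psi\bD[-n]$.

In particular, let $k$ be a perfect field. The functors
\[A\longmapsto R\Gamma_{\et}\big(A((t_n))\cdots((t_1)),\Omega^q_{\log}\big)\]
on perfect $k$-algebras extend to adelic complexes on $\Spec k$, and those attached to $q$ and $n-q$ are dual to each other.
\end{corletter}

Let us compare with earlier work. Compact supports for coherent sheaves were defined by Deligne using pro-objects \cite[Appendix]{Har66}, and by Clausen and Scholze using solid modules \cite{Sch19}. Kipp has built a solid six-functor formalism for syntomic cohomology, whose coefficients are $F$-gauges \cite{Kip26}. Dualities between ind-objects and pro-objects are known for logarithmic forms on the complement of a normal crossings divisor \cite{JSZ18,KM26} and for local fields with perfect residue field \cite{Suz13}. For higher local fields, Kato obtained a Pontryagin duality inside formally iterated categories of ind-pro-objects \cite{Kat00}. The additional point here is that iterated objects of every depth are sheaves on one site and are reflexive for its derived $\Hom$.

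The set-theoretic obstruction of Remark~\ref{rem:CH} is the one found by Clausen and Scholze for condensed abelian groups, see \cite{BLH24}. Theorem~\ref{thmB} is a derived relative of Specker's theorem $\Hom(\prod\bZ,\bZ)=\bigoplus\bZ$ \cite{Spe50}. Sheaves on the Baire space have long been used in logic to obtain such continuity principles \cite{HM84}.

\subsection{Notation}
\begin{enumerate}
\item We fix a prime $p$ and a connected, regular, separated, Noetherian and $F$-finite $\bF_p$-scheme $B$. Apart from objects of our sites, all schemes are separated and of finite type over $B$. By \cite[Remark 13.6]{Gab04}, every affine Noetherian $F$-finite scheme is of this kind for a suitable $B$.
\item A \emph{chart} is an affine space over an affine open subset of $B$. Every scheme has a finite cover by affine open subsets which are closed subschemes of charts.
\item Derived categories are viewed as stable $\infty$-categories and functors between them are derived, so $f_*$ means $Rf_*$. An unadorned $\otimes$ is over $\bF_p$. For a closed subscheme $Z\subset X$ with open complement $j$, we put $\Gamma_Z=\fib(\id\to j_*j^*)$.
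\item Let $\omega_B=\det\Omega^1_{B/\bF_p}$, with its Cartier operator $C$. For $\pi\colon X\to B$, let $\omega_X^\bullet$ be the residual complex representing $\pi^!\omega_B$. It inherits a Cartier operator $C\colon F_*\omega_X^\bullet\to\omega^\bullet_X$, which commutes with the traces of proper morphisms by transitivity of traces \cite[VI--VII]{Har66}. We write $\bD_G$ for Grothendieck duality with respect to $\omega_X^\bullet$.
\end{enumerate}

\section{The Polish site}

In this section we define the site $X_{\Pol}$ and transport Kato's duality to it.

\subsection{Recollections}

An algebra $A$ over an $\bF_p$-algebra $R$ is \emph{relatively perfect} if the map $A\otimes_RF_*R\to F_*A$, $a\otimes r\mapsto a^pr$, is bijective. It is \emph{FRP} if it is also flat. The site $X_{\FRP}$ consists of the FRP $X$-schemes with the \'etale topology. A quasi-coherent sheaf $M$ gives a sheaf $A\mapsto M\otimes_RA$ on it, which we also denote by $M$. The sheaves attached to $M$ and $F_*M$ are canonically isomorphic, so we can define
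\[\omega_{X,\log}=\fib(C-1\colon\omega_X^\bullet\to\omega_X^\bullet).\]
We will use the following known results.

\begin{thm}\label{thm:known}
Let $P=\Spec R$ be a chart, and let $i\colon Z\to X$ be a closed immersion with ideal $I$.
\begin{enumerate}
\item\label{K1} Every relatively perfect $R$-algebra is flat. The sheaf $\cO$ on $P_{\FRP}$ is represented by $A_1=\colim_n\Sym_R((F^n_*R)^\vee)$, where the transition maps are homomorphisms of vector groups \cite[Propositions 5.2 and 1.4]{Kat86}, \cite[\S2]{BS20}.
\item\label{K2} If $X$ is affine, then reduction modulo $I$, from FRP algebras over $X$ to FRP algebras over $Z$, has a right adjoint $A\mapsto A^{\can}$. The ring $A^{\can}$ is $I$-adically complete and $A^{\can}/IA^{\can}=A$ \cite[Proposition 1.1]{Kat87}, \cite[\S2]{BR26}.
\item\label{K3} For a vector bundle $E$ on $P$, the boundary map $\omega_P^\bullet\to\omega_{P,\log}[1]$ induces an isomorphism $\bD_G(E)[-1]\cong\RHom(E,\omega_{P,\log})$ on $P_{\FRP}$. If $r$ is the rank of $\Omega^1_{P/\bF_p}$, then the sheaves $\Omega^q_{\log}$ lie in $D_0(P)$ and $\Omega^{r-q}_{\log}\cong\RHom(\Omega^q_{\log},\Omega^r_{\log})$ \cite[\S\S3--4]{Kat86}. Moreover $\omega_{P,\log}=\Omega^r_{\log}[\dim(P/B)]$ \cite[Proposition 3.4]{Kat87}, \cite[\S4.1]{BR26}.
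\item\label{K4} The trace identifies $i_*\omega_{Z,\log}$ with $\Gamma_Z\omega_{X,\log}$ on $X_{\FRP}$ \cite[\S3.3]{BR26}.
\item\label{K5} Pullback embeds $D^b_c(X_{\et},\bF_p)$ fully faithfully in $D_0(X)$, and $\RHom(-,\omega_{X,\log})$ carries it onto the category of dual-constructible complexes \cite[\S4.1 and Theorem B]{BR26}.
\end{enumerate}
\end{thm}

For a pointed set $(Y,y)$, put $\bF_p\langle Y\rangle=\bF_p[Y]/\bF_p[y]$. We also need the $\bF_p$-linear form of the Breen--Deligne resolution.

\begin{lemma}\label{lem:resolution}
Every $\bF_p$-vector space $V$ has a left resolution, functorial in $V$, each term of which is a finite direct sum of functors $\bF_p\langle V^a\rangle$.
\end{lemma}
\begin{proof}
On finite-dimensional spaces, the identity functor has a resolution by finitely generated projective functors \cite[\S10]{FLS94}, which can be taken to be finite sums of functors $\bF_p[V^a]$. Remove the constant summands and pass to filtered colimits.
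\end{proof}

\subsection{Families of algebras}

By a \emph{Polish space} we always mean a zero-dimensional one, that is, a space homeomorphic to a closed subset of $\bN^\bN$. These spaces are stable under countable limits, countable disjoint unions and open subspaces. Every open cover of a Polish space is refined by a countable partition into clopen subsets. A sheaf on it is therefore a functor on clopen subsets which turns partitions into products, and taking global sections is exact.

\begin{definition}
A \emph{family} over $\Spec R$ is a pair $T=(S,\cA)$, where $S$ is a Polish space and $\cA$ is a sheaf of $R$-algebras on $S$ with FRP stalks. A family over a scheme $X$ is a family over an affine open subset of $X$. A morphism $(S',\cA')\to(S,\cA)$ consists of a continuous map $\varphi\colon S'\to S$ and a homomorphism $\varphi^{-1}\cA\to\cA'$ over $X$.

The \emph{Polish site} $X_{\Pol}$ is the category of families over $X$, with the topology generated by the following covers of $T=(S,\cA)$:
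\begin{enumerate}[label=(\alph*)]
\item the restrictions $T|_{U_\alpha}$, for an open cover $S=\bigcup U_\alpha$;
\item the families $(S,\cA\otimes_{\cA(S)}A_\alpha)$, for a finite set of \'etale $\cA(S)$-algebras $A_\alpha$ whose spectra cover $\Spec\cA(S)$.
\end{enumerate}
The topology generated by (a) alone is the \emph{open topology}.
\end{definition}

To have small sites, we only allow rings smaller than a fixed large strong limit cardinal of uncountable cofinality.

\begin{remark}\label{rem:limits}
For a finite $R$-module $M$ we have $\Gamma(S,\cA\otimes_RM)=\cA(S)\otimes_RM$, by exactness of global sections. Hence $\cA(S)$ is FRP. Families over $\Spec R$ have countable disjoint unions and countable products. The product of the $(S_i,\cA_i)$ is $\prod S_i$ with the tensor product of the inverse images of the $\cA_i$. Over a chart, FRP algebras are stable under all colimits by Theorem~\ref{thm:known}\eqref{K1}, so families have all countable limits.
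\end{remark}

Let $\cP(X)$ be the category of $D(\bF_p)$-valued sheaves for the open topology. These are the presheaves which turn countable partitions into products. We say that $M\in\cP(X)$ has \emph{amplitude in $[a,b]$} if $M(T)\in D^{[a,b]}(\bF_p)$ for all $T$. The \emph{stalk} of $M$ at a point $s$ of a family $T$ is $\colim_{U\ni s}M(T|_U)$.

Products of vector spaces are exact, so the presheaves $T\mapsto H^k(M(T))$ are again sheaves for the open topology. Hence truncations in $\cP(X)$ are computed on values, products are exact, and stalks detect isomorphisms. Sheafification for the open topology takes place on each space $S$ separately, so colimits and tensor products in $\cP(X)$ are computed on stalks.

We view $D(X_{\Pol})=D(X_{\Pol},\bF_p)$ as a full subcategory of $\cP(X)$. It is stable under limits and under $\RHom(K,-)$ for all $K\in\cP(X)$. It is also stable under sums of objects whose amplitudes are uniformly bounded below. Indeed, the \v Cech nerve of a cover of type (b) lives over a single space $S$, and uniformly bounded below totalizations of sheaves on $S$ commute with sums.

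\begin{construction}\label{constr:finitary}
Call $G\in D^+(X_{\FRP},\bF_p)$ \emph{finitary} if $A\mapsto G(A):=R\Gamma(\Spec A,G)$ commutes with filtered colimits. Bounded complexes of quasi-coherent sheaves are finitary, hence so are $\omega_{X,\log}$ and all objects of $D_0(X)$.

Sheafifying $(S,\cA)\mapsto G(\cA(S))$ for the open topology gives an object of $\cP(X)$ with stalks $G(\cA_s)$. It satisfies descent for covers of type (b), as one checks on stalks, so it lies in $D(X_{\Pol})$. This construction is left adjoint to the restriction to one-point families, and the unit is an isomorphism. It is therefore fully faithful. From now on we regard finitary complexes as objects of $D(X_{\Pol})$.
\end{construction}

\begin{construction}
Let $f\colon Y=\Spec R'\to X=\Spec R$. We set
\[(f_*N)(S,\cA)=N(S,\cA\otimes_RR').\]
This functor $\cP(Y)\to\cP(X)$ commutes with limits and colimits and sends $D(Y_{\Pol})$ to $D(X_{\Pol})$. It has a left adjoint $f^{-1}$, which is symmetric monoidal because base change preserves finite products of families. Hence
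\begin{equation}\label{eq:adjunction}
f_*\RHom(f^{-1}M,N)\cong\RHom(M,f_*N).
\end{equation}
Sheafifying and gluing, we obtain adjoint functors $(f^{-1},f_*)$ between $D(X_{\Pol})$ and $D(Y_{\Pol})$ for any morphism of schemes. The functor $f_*$ can be computed from a finite affine cover of $Y$. On finitary complexes it agrees with the direct image on Kato's site, as one sees on stalks, and so on quasi-coherent complexes it is the usual derived direct image.
\end{construction}

When we map $f^{-1}M$ or $M\otimes N$ to an object of $D(X_{\Pol})$, it makes no difference whether they are formed in $\cP$ or in $D$. We use this without comment.

\begin{lemma}\label{lem:inverse-images}
\begin{enumerate}
\item For a closed immersion $i$ of affine schemes, we have $(i^{-1}M)(S,\cA)=M(S,\cA^{\can})$ in $\cP$, where $\cA^{\can}(U)=\cA(U)^{\can}$ for clopen $U$.
\item Let $P=\Spec R$ be a chart and $\pi\colon\bA^N_P\to P$ the projection. Then $(\pi^{-1}M)(S,\cA)=M(S,\cA^\flat)$ in $\cP$, where $\cA^\flat(U)=\cA(U)^\flat$ and
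\[A^\flat=\lim_n\,A\otimes_RF^n_*R,\qquad\text{with transition maps }a\otimes r\mapsto a^p\otimes r.\]
\end{enumerate}
In both cases the inverse image commutes with limits, colimits and truncations in $\cP$.
\end{lemma}
\begin{proof}
The transition maps in (2) are the relative Frobenius maps of the successive Frobenius twists of $A$. Since $F_*R$ is finite projective, twisting commutes with the limit, and the relative Frobenius of $A^\flat$ is the shift of the tower. So $A^\flat$ is relatively perfect, hence FRP. A relatively perfect algebra is identified with all its twists, so any map from it to $A$ lifts uniquely to $A^\flat$. Thus $A\mapsto A^\flat$ is right adjoint to base change, just as $A\mapsto A^{\can}$ is.

Right adjoints preserve products, so $\cA^{\can}$ and $\cA^\flat$ are sheaves. The resulting functors on families are left adjoint to base change. This gives the two formulas, and the last assertion follows from them.
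\end{proof}

\subsection{Duality for coherent sheaves}

Put $\bD=\RHom(-,\omega_{X,\log})$. For all $K$ and $L$ we have
\begin{equation}\label{eq:symmetry}
\RHom(K,\bD L)\cong\bD(K\otimes L)\cong\RHom(L,\bD K).
\end{equation}

\begin{lemma}\label{lem:closed}
Let $i\colon Z\to X$ be a closed immersion. Then $i_*\colon D(Z_{\Pol})\to D(X_{\Pol})$ is fully faithful, and there are natural isomorphisms
\[i_*\RHom(N,N')\cong\RHom(i_*N,i_*N'),\qquad i_*\bD i^{-1}K\cong\Gamma_Z\bD K,\qquad i_*\bD N\cong\bD i_*N.\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:inverse-images} and Theorem~\ref{thm:known}\eqref{K2}, the counit $i^{-1}i_*\to\id$ is an isomorphism. This gives full faithfulness and, by \eqref{eq:adjunction}, the first formula. The second follows from \eqref{eq:adjunction} and Theorem~\ref{thm:known}\eqref{K4}. For the third, take $K=i_*N$ in the second. A family $(S,0)$ has the empty cover, so $i_*N$ and its dual vanish outside $Z$, and hence $\Gamma_Z\bD i_*N=\bD i_*N$.
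\end{proof}

\begin{lemma}\label{lem:representable}
Let $P=\Spec R$ be a chart and let $G$ be finitary. Let $H=\Spec A_H$ be an $\bF_p$-vector space object in affine FRP $P$-schemes, viewed as a one-point family.
\begin{enumerate}
\item The complex $\RHom(H,G)$ formed on $P_{\FRP}$ is finitary, and it agrees with the one formed on $P_{\Pol}$.
\item If $H$ is the limit in affine schemes of a tower of such objects $H_n$, then $\RHom(H,G)=\colim_n\RHom(H_n,G)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Resolve $H$ by Lemma~\ref{lem:resolution}. Since $G$ is bounded below, each cohomological degree involves only finitely many terms, so we may replace $H$ by $\bF_p[H^a]$. The stalk of $\RHom(\bF_p[H^a],G)$ at a point $s$ of $(S,\cA)$ is $G(\cA_s\otimes_RA_H^{\otimes_Ra})$. This is also the value at $\cA_s$ of the complex formed on $P_{\FRP}$, and it commutes with filtered colimits in $\cA_s$ and in $A_H$.
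\end{proof}

\begin{proposition}\label{prop:coherent}
For every scheme $X$ and every bounded complex $M$ of coherent sheaves, the boundary map $\omega_X^\bullet\to\omega_{X,\log}[1]$ induces an isomorphism $\bD_G(M)[-1]\cong\bD M$ in $D(X_{\Pol})$.
\end{proposition}
\begin{proof}
The question is local, and both sides commute with direct image along closed immersions (Lemma~\ref{lem:closed}). We may thus assume that $X$ is a chart, and then that $M$ is a vector bundle. A vector bundle is representable by Theorem~\ref{thm:known}\eqref{K1}. The claim follows from Lemma~\ref{lem:representable}(1) and Theorem~\ref{thm:known}\eqref{K3}.
\end{proof}

\section{Morphisms out of countable products}

Throughout this section $P$ is a chart, and sheaves are taken for the open topology. Since open covers are refined by partitions, an epimorphism of sheaves is surjective on every family. In particular, products of epimorphisms are epimorphisms.

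\begin{definition}
A sheaf of sets $Y$ is \emph{covered} if it receives an epimorphism from a single family. It is \emph{presented} if moreover $T\times_YT'$ is covered for all maps $T\to Y\leftarrow T'$ from families. An object of $\cP(P)$ is \emph{presented} if it has finite amplitude and its cohomology sheaves are presented.
\end{definition}

\begin{lemma}\label{lem:presented}
\begin{enumerate}
\item Families are presented. Presented sheaves of sets are stable under finite limits, countable products and countable coproducts. If $Y'\to Y$ is an epimorphism with $Y'$ presented and $Y'\times_YY'$ covered, then $Y$ is presented.
\item Every presented sheaf $Y$ has a hypercover $T_\bullet\to Y$ in which each $T_k$ is a family.
\item Presented objects of $\cP(P)$ are stable under cones, shifts and direct summands, and under countable sums and products of objects with a common finite amplitude.
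\end{enumerate}
\end{lemma}
\begin{proof}
(1) Families have countable limits and countable disjoint unions (Remark~\ref{rem:limits}). So they are presented, and covered sheaves are stable under countable products and coproducts. A fibre product of covered sheaves over a presented sheaf is covered.

Consider now the condition on $T\times_YT'$. It passes to subsheaves of $Y$. It passes to countable coproducts, because a map $T\to\coprod Y_i$ partitions $T$. It passes to countable products: if families $T_i$ cover $T\times_{Y_i}T'$, then the fibre product of all the $T_i$ over $T\times T'$ covers $T\times_{\prod Y_i}T'$. This proves the stability assertions. For the last one, lift $T$ and $T'$ to $Y'$. Then $T\times_YT'$ is the fibre product of $T\times T'$ and $Y'\times_YY'$ over $Y'\times Y'$.

(2) Construct $T_\bullet$ inductively. Each matching object is presented by (1), so it is covered by a family.

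(3) It suffices to treat sheaves of vector spaces. Kernels, cokernels and countable products are handled by (1). Given an extension $0\to M'\to M\to M''\to0$, lift a cover $T\to M''$ to $M$. The epimorphism $T\times M'\to M$ has equivalence relation $(T\times_{M''}T)\times M'$, so $M$ is presented. Finally, $\bigoplus M_i$ is the quotient of $\coprod_n\prod_{i<n}M_i$ by the equivalence relation $\coprod_{n,n'}\prod_{i<\min(n,n')}M_i$.
\end{proof}

For a sequence of pointed sheaves $Y_i$, put $Y_{\ge n}=\prod_{i\ge n}Y_i$. The base points give inclusions $Y_{\ge n+1}\to Y_{\ge n}$. For complexes we use the same notation, and also $M_{<n}=\bigoplus_{i<n}M_i$.

\begin{proposition}\label{prop:tails}
Let $G$ be finitary and let $Y_0,Y_1,\dots$ be presented pointed sheaves of sets. Then
\[\colim_n\RHom(\bF_p\langle Y_{\ge n}\rangle,G)=0.\]
\end{proposition}
\begin{proof}
Assume first that each $Y_i=(S_i,\cA_i)$ is a family, with base point lying over $s_i\in S_i$. Fix a family $T=(S,\cA)$ and a point $s\in S$. After shrinking $S$, a cohomology class of the stalk at $s$ is represented, for some $m$, by a class
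\[\gamma\in H^k\big(G(T\times Y_{\ge m})\big)\]
which vanishes on the base point section $T\to T\times Y_{\ge m}$. For $n\geq m$, let
\[q_n\colon T\times Y_{\ge m}\longrightarrow T\times\prod_{m\le i<n}Y_i\]
be the projection, and let $\sigma=(s,s_m,s_{m+1},\dots)$. The stalk at $\sigma$ of the sheaf of algebras of $T\times Y_{\ge m}$ is the colimit of the stalks at the points $q_n(\sigma)$. As $G$ is finitary, the germ of $\gamma$ at $\sigma$ comes from a germ at $q_n(\sigma)$ for some $n$. Thus, on a neighbourhood $W$ of $\sigma$, the class $\gamma$ is pulled back along $q_n$.

By definition of the product topology, we may enlarge $n$ so that $W$ contains
\[U\times\{s_m\}\times\dots\times\{s_{n-1}\}\times\prod_{i\ge n}S_i\]
for a neighbourhood $U$ of $s$. The inclusion $T|_U\times Y_{\ge n}\to T\times Y_{\ge m}$ then lands in $W$, and its composite with $q_n$ factors through the projection to $T|_U$. Hence the restriction of $\gamma$ to $T|_U\times Y_{\ge n}$ is pulled back from $T|_U$. It vanishes on the base point section, so it is zero.

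In general, choose hypercovers $T_{i,\bullet}\to Y_i$ by families, and point them by lifting the base points to $T_{i,0}$. On every family these maps evaluate to trivial Kan fibrations, hence so do their products. Therefore $\bF_p\langle T_{\ge n,\bullet}\rangle$ is a resolution of $\bF_p\langle Y_{\ge n}\rangle$, compatibly with $n$. Since $G$ is bounded below, only finitely many simplicial degrees contribute to each cohomological degree, and we conclude by the first case.
\end{proof}

\begin{thm}\label{thm:slender}
Let $G$ be finitary, and let $M_i$, $N_i$ $(i\ge0)$ be presented objects of $\cP(P)$ with a common finite amplitude. Then
\[\colim_n\RHom(M_{\ge n},G)=0\qquad\text{and}\qquad\colim_n\RHom(M_{\ge n}\otimes N_{\ge n},G)=0.\]
In particular, $\bigoplus_i\RHom(M_i,G)\to\RHom(\prod_iM_i,G)$ is an isomorphism.
\end{thm}
\begin{proof}
Truncations commute with products, so we may assume that all $M_i$ and $N_i$ are sheaves in degree $0$. Apply Lemma~\ref{lem:resolution} to $M_{\ge n}$ and $N_{\ge n}$. As $G$ is bounded below, it suffices to prove the vanishing with source
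\[\bF_p\langle M_{\ge n}^a\rangle\qquad\text{or}\qquad\bF_p\langle M_{\ge n}^a\rangle\otimes\bF_p\langle N_{\ge n}^b\rangle.\]
The second sheaf is naturally a direct summand of $\bF_p\langle M_{\ge n}^a\times N_{\ge n}^b\rangle$. So Proposition~\ref{prop:tails} applies, with $Y_i=M_i^a$ or $Y_i=M_i^a\times N_i^b$. The last assertion follows from the triangles $M_{\ge n}\to\prod_iM_i\to M_{<n}$.
\end{proof}

\section{Adelic complexes}

\subsection{First definitions and direct images}

\begin{definition}\label{def:adelic}
Let $\cC_0(X)\subset D(X_{\Pol})$ consist of the coherent sheaves. Let $\cC_{m+1}(X)$ be the closure under extensions and direct summands of the objects
\[\bigoplus_{i\in\bN}M_i[\epsilon]\quad\text{and}\quad\prod_{i\in\bN}M_i[\epsilon],\qquad M_i\in\cC_m(X),\quad\epsilon\in\{-1,0,1\}.\]
The objects of $\cC_m(X)$ are the \emph{adelic complexes of level $m$}, and $D_{\ad}(X)=\bigcup_m\cC_m(X)$.
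\end{definition}

The category $D_{\ad}(X)$ is a thick subcategory of $D(X_{\Pol})$. It contains $D_0(X)$ as a full subcategory by Construction~\ref{constr:finitary}, and in particular it contains $\bF_p=\fib(F-1\colon\cO\to\cO)$. Complexes of level $m$ have amplitude in $[-m,m]$, so the sums above may be computed in $\cP(X)$. A sequential colimit or limit of complexes of level $m$ has level $m+1$. In particular, a countably generated quasi-coherent sheaf has level $1$.

\begin{lemma}\label{lem:adelic-presented}
Let $P$ be a chart and $M\in D_{\ad}(P)$. Then $M$ is presented. So is $\pi^{-1}M\in\cP(\bA^N_P)$, for the projection $\pi\colon\bA^N_P\to P$.
\end{lemma}
\begin{proof}
The sheaf $\cO$ is a one-point family by Theorem~\ref{thm:known}\eqref{K1}, and $\pi^{-1}\cO$ is its base change. Coherent sheaves on $P$ have finite projective resolutions. Now use induction on the level, with Lemmas~\ref{lem:presented} and~\ref{lem:inverse-images}.
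\end{proof}

Our proofs are d\'evissages to coherent sheaves, which we organize as follows.

\begin{definition}
An exact functor $\Phi\colon D_{\ad}(X)\to D(Y_{\Pol})$ is \emph{admissible} if $\Phi(\cC_0(X))\subset\cC_c(Y)$ for some $c$, and $\Phi$ commutes with countable sums and products of complexes of a common level. For a contravariant functor, we ask instead that it exchange such sums and products.
\end{definition}

\begin{lemma}\label{lem:devissage}
An admissible functor sends $\cC_m(X)$ into $\cC_{m+c}(Y)$. Composites of admissible functors are admissible. A natural transformation between admissible functors is an isomorphism if it is one on coherent sheaves.
\end{lemma}
\begin{proof}
The first and third assertions follow by induction on the level, and the second follows from the first.
\end{proof}

\begin{lemma}\label{lem:direct}
\begin{enumerate}
\item Restriction to an open subscheme is admissible, and so is $f_*$ for every morphism $f$.
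\item For a closed immersion $i\colon Z\to X$, there is a $c$ such that $\Gamma_Z(\cC_m(X))\subset i_*\cC_{m+c}(Z)$ for all $m$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The case of restriction is clear. The functor $f_*$ commutes with products. It commutes with the sums in question for affine schemes, and hence in general by using finite affine covers. For coherent $M$, the sheaves $R^qf_*M$ are countably generated, and they vanish outside a range independent of $M$.

(2) The functor $i_*$ is fully faithful and admissible, and $\Gamma_Z$ is admissible. By induction on the level, it suffices to treat a coherent sheaf $M$. Then $\Gamma_ZM$ is the usual local cohomology complex, and it lives in a range of degrees independent of $M$. Each cohomology sheaf is the union of a sequence of coherent sheaves supported on $Z$. Each of these is a finite extension of coherent $\cO_Z$-modules, so it lies in $i_*\cC_1(Z)$.
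\end{proof}

\begin{corollary}\label{cor:local}
Let $X=V_1\cup\dots\cup V_r$ be an open cover, and let $k_a\colon V_a\to P_a$ be closed immersions. There is a $c$ such that $M\in D(X_{\Pol})$ has level $m+c$ whenever all $k_{a*}(M|_{V_a})$ have level $m$. An exact functor $\Phi$ with values in $D(X_{\Pol})$ is admissible if all the functors $k_{a*}(\Phi(-)|_{V_a})$ are.
\end{corollary}
\begin{proof}
Since $\Gamma_{V_a}k_{a*}=k_{a*}$, Lemma~\ref{lem:direct}(2) bounds the level of $M|_{V_a}$. The complex $M$ is a finite extension of shifts of the direct images of its restrictions to the intersections of the $V_a$, so Lemma~\ref{lem:direct}(1) bounds its level. The last assertion follows, because the functors $M\mapsto k_{a*}(M|_{V_a})$ are admissible and jointly conservative.
\end{proof}

\subsection{Biduality}

\begin{thm}[Part (1) of Theorem~\ref{thmA}]\label{thm:biduality}
The functor $\bD$ is admissible, and $M\to\bD\bD M$ is an isomorphism for all $M\in D_{\ad}(X)$.
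\end{thm}
\begin{proof}
By Corollary~\ref{cor:local} and Lemma~\ref{lem:closed}, it is enough to prove admissibility on a chart. The functor $\bD$ turns sums into products. It turns products of complexes of a common level into sums, by Theorem~\ref{thm:slender} and Lemma~\ref{lem:adelic-presented}. For a coherent sheaf $M$, Proposition~\ref{prop:coherent} shows that $\bD M$ is a coherent complex in a range of degrees independent of $M$. So $\bD$ is admissible.

Biduality holds for coherent sheaves, by Proposition~\ref{prop:coherent} and Grothendieck's biduality theorem. It holds in general by Lemma~\ref{lem:devissage}.
\end{proof}

The next corollary will produce all our left adjoints.

\begin{corollary}\label{cor:reflection}
Let $K\in D(X_{\Pol})$ be such that $\bD K$ is adelic. Then for every adelic $N$, the map $\RHom(\bD\bD K,N)\to\RHom(K,N)$ is an isomorphism.
\end{corollary}
\begin{proof}
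The dual of $K\to\bD\bD K$ is a left inverse of the biduality isomorphism of $\bD K$, so it is an isomorphism. Write $N=\bD\bD N$ and apply \eqref{eq:symmetry}.
\end{proof}

\subsection{Internal Hom}

\begin{lemma}\label{lem:breen}
Let $P=\Spec R$ be a chart. There is a $c$ such that $\RHom(M,N)$ has level $c$ for all coherent sheaves $M$ and $N$.
\end{lemma}
\begin{proof}
The sheaf $M$ has a projective resolution of length at most $\dim P$, so we may assume that $M=\cO$. Resolve $\cO$ by Lemma~\ref{lem:resolution}. Then $\RHom(\cO,N)$ is the quasi-coherent complex $L^\bullet\otimes_RN$, where $L^\bullet$ lives in degrees $\ge0$ and its terms are finite sums of augmentation ideals of tensor powers of $A_1$. These terms are flat and countably generated.

We claim that $H^q(L^\bullet)=0$ for $q>0$. This can be checked after the faithfully flat base change to the perfection $R_{\perf}$. The ring $A_1\otimes_RR_{\perf}$ is perfect. By Theorem~\ref{thm:known}\eqref{K1}, it is therefore the colimit of the coordinate rings of a tower of perfections $H_n$ of vector groups. It follows that
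\[H^q(L^\bullet\otimes_RR_{\perf})=\colim_n\Ext^q_{\bF_p}(H_n,\mathbb G_a),\]
where the Ext groups are taken on the perfect site of $R_{\perf}$. Breen's theorem \cite{Bre81} states that $\Ext^q_{\bF_p}(\mathbb G_a,\mathbb G_a)=0$ on this site for $q>0$. Each $H_n$ is a direct summand of a power of $\mathbb G_a$, so the claim follows.

As $N$ has a finite projective resolution, $L^\bullet\otimes_RN$ has no cohomology in positive degrees either. So $\RHom(\cO,N)$ is a countably generated quasi-coherent sheaf, and it has level $1$.
\end{proof}

\begin{thm}\label{thm:hom}
If $M$ and $N$ are adelic, then so is $\RHom(M,N)$. The formula $M\hot N=\bD\bD(M\otimes N)$ makes $D_{\ad}(X)$ a closed symmetric monoidal category, with unit $\bF_p$ and internal Hom $\RHom$.
\end{thm}
\begin{proof}
For the first assertion we may assume that $X$ is a chart, by Corollary~\ref{cor:local} and Lemma~\ref{lem:closed}. By biduality and \eqref{eq:symmetry}, it suffices to prove the following: for $M\in\cC_m(X)$ and $N\in\cC_{m'}(X)$, the complex $\bD(M\otimes N)$ is adelic, of a level depending only on $m$ and $m'$.

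We use induction on $m+m'$. The case $m=m'=0$ follows from Proposition~\ref{prop:coherent} and Lemma~\ref{lem:breen}. Complexes of a given positive level are stable under extensions and summands, and a shift costs one level. So if $m>0$, we may assume that $M$ is a sum or a product of complexes $M_i\in\cC_{m-1}(X)$, and likewise for $N$. Up to symmetry there are three cases.

If $M=\bigoplus M_i$, then $\bD(M\otimes N)=\prod\bD(M_i\otimes N)$.

If $M=\prod M_i$ and $N$ is coherent, then $\bD N$ is finitary. Theorem~\ref{thm:slender} gives $\bD(M\otimes N)=\RHom(M,\bD N)=\bigoplus\bD(M_i\otimes N)$.

If $M=\prod M_i$ and $N=\prod N_i$, let $Q_n$ be the cone of $M_{\ge n}\otimes N_{\ge n}\to M\otimes N$. The second vanishing in Theorem~\ref{thm:slender} gives $\bD(M\otimes N)=\colim_n\bD Q_n$. Moreover
\[\bD Q_n\cong\bD(M_{<n}\otimes N)\oplus\bD(M_{\ge n}\otimes N_{<n}),\]
where $M_{<n}$ has level $m-1$, $M_{\ge n}$ has level $m$, and $N_{<n}$ has level $m'-1$.

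In each case the induction hypothesis gives the required bound.

By Corollary~\ref{cor:reflection}, for all adelic $L$ we now have
\[\RHom(M\hot N,L)\cong\RHom(M\otimes N,L)\cong\RHom(M,\RHom(N,L)).\]
Iterating, any bracketing of $M_1\hot\cdots\hot M_r$ corepresents $\Hom(M_1\otimes\dots\otimes M_r,-)$ on $D_{\ad}(X)$. This gives the symmetric monoidal structure.
\end{proof}

\subsection{Inverse images}

\begin{construction}\label{constr:tower}
Let $f\colon Y=\bA^N_X\to X=\Spec R$ be the projection, and let $M$ be a bounded complex of quasi-coherent sheaves on $X$. Let $M^{(n)}$ be the quasi-coherent pullback of $F^n_*M$ to $Y$. Its value on an FRP algebra $A$ over $Y$ is $F^n_*M\otimes_RA$. The maps $m\otimes a\mapsto m\otimes a^p$ form a tower
\[\cdots\longrightarrow M^{(2)}\longrightarrow M^{(1)}\longrightarrow M^{(0)}.\]
If $A$ is instead an FRP algebra over $X$, the same formula defines isomorphisms. We therefore obtain compatible maps $u_n\colon M\to f_*M^{(n)}$, or equivalently $f^{-1}M\to M^{(n)}$.
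\end{construction}

\begin{thm}\label{thm:pullback}
Let $f\colon Y\to X$ be a morphism.
\begin{enumerate}
\item The functor $f^*=\bD\bD f^{-1}$ is admissible. It is left adjoint to $f_*\colon D_{\ad}(Y)\to D_{\ad}(X)$ and symmetric monoidal, and $f_*\RHom(f^*M,N)\cong\RHom(M,f_*N)$ for adelic $M$ and $N$.
\item In the situation of Construction~\ref{constr:tower}, assume that $M$ has coherent cohomology. Then the maps $u_n$ induce an isomorphism $f^*M\cong\lim_nM^{(n)}$ in $D(Y_{\Pol})$.
\end{enumerate}
\end{thm}
\begin{proof}
We show that $\bD f^{-1}$ is admissible and that, in the situation of (2), the map
\begin{equation}\label{eq:tower}
\colim_n\bD M^{(n)}\longrightarrow\bD f^{-1}M
\end{equation}
is an isomorphism.

First let $f$ be the projection $\pi\colon Q=\bA^N_P\to P$ onto a chart. By Lemma~\ref{lem:inverse-images}, the functor $\pi^{-1}$ preserves sums, products and amplitudes in $\cP$. Lemma~\ref{lem:adelic-presented} and Theorem~\ref{thm:slender} then show that $\bD\pi^{-1}$ exchanges sums and products of complexes of a common level. For a vector bundle $E$ on $P$, Lemma~\ref{lem:inverse-images} gives
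\[(\pi^{-1}E)(S,\cA)=E\otimes_R\cA(S)^\flat=\lim_nF^n_*E\otimes_R\cA(S),\]
with an underived limit. So $\pi^{-1}E$ is the limit of the vector bundles $E^{(n)}$ in the category of affine FRP $Q$-schemes. By Lemma~\ref{lem:representable}(2), the map \eqref{eq:tower} is an isomorphism for $E$. Since $M\mapsto M^{(n)}$ is exact, it is an isomorphism for all bounded complexes with coherent cohomology. If $M$ is a coherent sheaf, then so are the $M^{(n)}$, and \eqref{eq:tower} bounds the level of $\bD\pi^{-1}M$ independently of $M$. Thus $\bD\pi^{-1}$ is admissible.

In general, the question is local by Corollary~\ref{cor:local}. We may assume that there are closed immersions $i\colon X\to P$ and $k\colon Y\to Q=\bA^N_P$ with $\pi k=if$. Then $f^{-1}=f^{-1}i^{-1}i_*=k^{-1}\pi^{-1}i_*$, and Lemma~\ref{lem:closed} gives
\[k_*\bD f^{-1}\cong\Gamma_Y\bD\pi^{-1}i_*.\]
The right hand side is admissible, hence so is $\bD f^{-1}$. If $Y=\bA^N_X$, then $(i_*M)^{(n)}=k_*M^{(n)}$, and applying $k_*$ to \eqref{eq:tower} gives $\Gamma_Y$ of the isomorphism \eqref{eq:tower} for $i_*M$.

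It follows that $f^*$ is admissible, and dualizing \eqref{eq:tower} proves (2). Corollary~\ref{cor:reflection} gives $\RHom(f^*M,N)\cong\RHom(f^{-1}M,N)$ for adelic $N$. With \eqref{eq:adjunction}, this proves the adjunction and its internal form. Finally, $f^*(M_1\hot\cdots\hot M_r)$ and $f^*M_1\hot\cdots\hot f^*M_r$ both corepresent $\Hom(f^{-1}M_1\otimes\dots\otimes f^{-1}M_r,-)$ on $D_{\ad}(Y)$.
\end{proof}

\section{The six operations}

\subsection{The main result}

For a morphism $f$, we set
\[f_!=\bD f_*\bD\qquad\text{and}\qquad f^!=\bD f^*\bD.\]
These functors are admissible. By biduality they are compatible with composition, $f_!$ is left adjoint to $f^!$, and $f^!\omega_{X,\log}\cong\omega_{Y,\log}$ for $f\colon Y\to X$.

\begin{thm}[Part (3) of Theorem~\ref{thmA}]\label{thm:six}
The following hold on adelic complexes.
\begin{enumerate}
\item If $f$ is proper, then $f_*\bD\cong\bD f_*$, so $f_!\cong f_*$. If $f$ is an open immersion, then $f^!\cong f^*$.
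\item For a closed immersion $i$ with open complement $j$, there are exact triangles
\[i_*i^!\to\id\to j_*j^*\qquad\text{and}\qquad j_!j^*\to\id\to i_*i^*.\]
\item There is a natural isomorphism $f_!(N\hot f^*M)\cong f_!N\hot M$.
\item Let $f\colon Y\to X$ and $g\colon X'\to X$ be morphisms, and let $f'\colon Y\times_XX'\to X'$ and $g'\colon Y\times_XX'\to Y$ be the projections. Then $f^*g_!\cong g'_!f'^*$ and $f^!g_*\cong g'_*f'^!$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) Let $f\colon Y\to X$ be proper. The coherent trace commutes with $C$, so it induces a map $f_*\omega_{Y,\log}\to\omega_{X,\log}$ compatible with the boundary maps. This gives a transformation $f_*\bD\to\bD f_*$ of admissible functors. On coherent sheaves, Proposition~\ref{prop:coherent} identifies it with the isomorphism of Grothendieck duality. We conclude by Lemma~\ref{lem:devissage}. For an open immersion, $f^*$ is restriction, which commutes with $\bD$.

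(2) Since $j^*i_*=0$, we have $\Hom(i_*N,M)=\Hom(i_*N,\Gamma_ZM)$, where $Z$ is the source of $i$. By Lemma~\ref{lem:direct}(2), $\Gamma_ZM$ is the direct image of an adelic complex on $Z$. This complex is then $i^!M$, because $i^!$ is right adjoint to $i_!\cong i_*$. This gives the first triangle, and the second is its dual.

(3) By Theorems~\ref{thm:hom} and~\ref{thm:pullback}, the dual of the left hand side is
\[f_*\RHom(f^*M,\bD N)\cong\RHom(M,f_*\bD N)\cong\RHom(M,\bD f_!N),\]
which is the dual of the right hand side.

(4) The two isomorphisms are dual to each other, so we prove the first. By Nagata compactification, we may assume that $g$ is an open immersion or proper. If $g$ is an open immersion, the right adjoints of the two sides are $g^*f_*$ and $f'_*g'^*$, which are isomorphic.

Let $g$ be proper. We show that the base change map $f^*g_*\to g'_*f'^*$ is an isomorphism. This is clear if $f$ is an open immersion. The assertion is local on $Y$ and stable under composition in $f$. So we may assume that $f$ is a closed immersion, or a projection $\bA^N_X\to X$ with $X$ affine.

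Suppose that $f$ is a closed immersion. Let $j$ and $j'$ be the open complements of $f$ and $f'$, and let $g''$ be the restriction of $g$ to them. By (2), it suffices to test the map on complexes $f'_*N$ and $j'_!N$. On $f'_*N$, both sides are $g'_*N$ by full faithfulness of $f_*$ and $f'_*$. On $j'_!N$, both sides vanish, since $f'^*j'_!=0$ and $f^*g_*j'_!\cong f^*j_!g''_!=0$.

Suppose that $f$ is a projection. Both functors are admissible, so it suffices to test the map on a coherent sheaf $M$. Choose a finite affine cover of $X'$, and let $K$ be the \v Cech complex of $M$. It represents $g_*M$ and has coherent cohomology. The tower $M^{(n)}$ of Construction~\ref{constr:tower} glues over $X'$. Its \v Cech complex is the tower $K^{(n)}$, compatibly with the maps $u_n$. By Theorem~\ref{thm:pullback}(2), the base change map is the composite of the isomorphisms
\[f^*g_*M\cong\lim_nK^{(n)}\cong g'_*\lim_nM^{(n)}\cong g'_*f'^*M.\qedhere\]
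\end{proof}

\begin{thm}[Part (4) of Theorem~\ref{thmA}]\label{thm:constructible}
The functor $\bD$ restricts to Kato's duality on $D_0(X)$. The embedding $D^b_c(X_{\et},\bF_p)\subset D_{\ad}(X)$ commutes with $f^*$, $f_!$ and tensor products, and $\bD$ carries it onto the dual-constructible complexes.
\end{thm}
\begin{proof}
By Proposition~\ref{prop:coherent}, $\bD$ preserves $D_0(X)$. For $M\in D_0(X)$, the restriction of $\bD M$ to one-point families is Kato's dual of $M$, by the adjunction of Construction~\ref{constr:finitary}. This proves the first assertion. The last one follows from Theorem~\ref{thm:known}\eqref{K5}.

The embedding is the inverse image from $X_{\et}$ to $X_{\Pol}$. It therefore commutes with $f^{-1}$, with $\otimes$, and with the left adjoint of restriction to an open subset. These operations preserve constructibility, so their results are already adelic. Hence they agree with $f^*$, $\hot$ and $j_!$. For proper $f$, the embedding commutes with $f_*$ by the proper base change theorem for torsion sheaves.
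\end{proof}

\subsection{Completion along flags}

\begin{lemma}\label{lem:completion}
Let $i\colon Z\to X$ be a closed immersion of affine schemes, and let $M\in D_{\ad}(X)$. Then $(i^*M)(S,\cA)=M(S,\cA^{\can})$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:inverse-images}, the right hand side is $i^{-1}M\in\cP(Z)$, and $i^{-1}$ commutes with sums and products. By biduality it suffices to show that $i^{-1}M$ is adelic, and for this it suffices to bound its level for coherent $M$. Let $I$ be the ideal of $Z$. The ring $\cA(S)^{\can}$ is flat and $I$-adically complete. By \cite[Tag 0912]{Stacks}, $i^{-1}M$ is the limit of the surjective tower $i^{-1}(M/I^nM)$. Its terms are finite extensions of coherent sheaves on $Z$, so $i^{-1}M$ has level $2$.
\end{proof}

\begin{corollary}\label{cor:flags}
Corollary~\ref{corC} holds.
\end{corollary}
\begin{proof}
Working on $X_a\setminus X_{a+2}$, we can write each factor of $\Psi$ as $i^*j_*$, with $i$ closed and $j$ its open complement. Apply $i^!$ to the triangle $j_!\to j_*\to i_*i^*j_*$. Since $i^!j_*=0$, we obtain $i^!j_!\cong i^*j_*[-1]$. Hence $\bD i^*j_*\cong i^!j_!\bD\cong i^*j_*\bD[-1]$, which proves the first assertion.

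For the second, take $B=\Spec k$ and $X_a=\{t_1=\dots=t_a=0\}\subset\bA^n_k$. The canonical lift of an algebra $A$ from $X_a$ to $X_{a-1}$ is $A[[t_a]]$. By Lemma~\ref{lem:completion}, the value of $\Psi\Omega^q_{\log}$ on a perfect $k$-algebra is the complex in the statement. Theorem~\ref{thm:known}\eqref{K3} gives $\bD\Omega^q_{\log}\cong\Omega^{n-q}_{\log}[n]$. So $\bD\Psi\Omega^q_{\log}\cong\Psi\Omega^{n-q}_{\log}$.
\end{proof}

\subsection{Why the category and the site must be enlarged}

Coherent sheaves cannot be avoided, even if one only cares about $\bF_p$.

\begin{proposition}\label{prop:forced}
For each $X$, let $\cT(X)\subset D_{\ad}(X)$ be a thick subcategory containing $\bF_p$. Assume that these are stable under direct images, and under $i^!$ for closed immersions $i$. Then $D_0(X)\subset\cT(X)$.
\end{proposition}
\begin{proof}
Let $P=\Spec R$ be a chart and $\pi\colon\bA^1_P\to P$ the projection. Then $\pi_*\bF_p[1]$ is the cone of $F-1$ on $\bigoplus_m\cO t^m$. The terms for which $m$ is a power of $p$ contribute the direct summand $\colim_F\cO$, which is the quasi-coherent sheaf attached to $R_{\perf}$. As $R$ is regular, it is a direct summand of $R_{\perf}$. So $\cT(P)$ contains $\cO$, and hence all coherent sheaves. For a closed subscheme of $P$ use $M\cong i^!i_*M$, and in general use a finite affine cover.
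\end{proof}

\begin{remark}\label{rem:CH}
Assume the continuum hypothesis. Then on Kato's site there is no system of thick subcategories which contains $\bF_p$, is stable under $f_*$ and $f^{-1}$, and satisfies biduality. To see this, let $B=\Spec\bF_p$, let $j$ be the inclusion of $\{x\neq0\}$ in $\bA^2$, and let $i$ be the inclusion of the origin. As above, such a system contains $\cO$. It then contains $i^{-1}j_*\cO$, which is the sheaf $A\mapsto A[[x,y]][1/x]$, and its direct summand $N=\bigoplus_\bN\prod_\bN\cO$.

For $\varphi\colon\bN\to\bN$, put $I_\varphi=\{(n,m):m\le\varphi(n)\}$. By Lemma~\ref{lem:representable}(2), Kato's dual of $N$ is $\prod\bigoplus\cO[-1]$, which on $B_{\FRP}$ equals $\colim_\varphi\prod_{I_\varphi}\cO[-1]$. So the first cohomology group of the bidual of $N$ is $\lim^1_\varphi\bigoplus_{I_\varphi}\bF_p$. This group is nonzero under the continuum hypothesis, by the argument given in \cite{MP88} for $\bZ$ (see also \cite[\S2]{BLH24}). On the other hand $H^1(B,N)=0$.

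On the Polish site, $\prod\bigoplus\cO$ is not the colimit of the $\prod_{I_\varphi}\cO$, because no nonempty open subset of $\bN^\bN$ is bounded by a single $\varphi$.
\end{remark}

\subsection{Coefficients in $\bZ/p^n$}

Let $\Lambda=\bZ/p^n$ with $n\ge2$. For $M\in D(X_{\Pol},\Lambda)$, put
\[\lambda(M)=M\otimes^L_\Lambda\bF_p\qquad\text{and}\qquad\rho(M)=\RHom_\Lambda(\bF_p,M).\]
We call $M$ \emph{adelic} if $\lambda(M)\in D_{\ad}(X)$. This includes a condition of finite Tor-dimension, as is usual for the six operations over $\Lambda$.

Let $W_n\omega_{X,\log}$ be the complex of \cite[\S4.1]{BR26}, for the dualizing complex induced by the top de Rham--Witt sheaf of $B$. It is finitary and has traces for proper morphisms. On a chart it is a shift of a flat $\Lambda$-module, whose $p$-torsion is $\omega_{X,\log}$ \cite[\S4.3]{BR26}. It also satisfies the analogue of Theorem~\ref{thm:known}\eqref{K4} \cite[\S3.3]{BR26}. Hence the natural map $\omega_{X,\log}\to\rho(W_n\omega_{X,\log})$, which is compatible with traces, is an isomorphism for every $X$.

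\begin{thm}\label{thm:pn}
Parts (1)--(3) of Theorem~\ref{thmA} hold for adelic complexes of $\Lambda$-modules, with $\bD=\RHom_\Lambda(-,W_n\omega_{X,\log})$. Constructible complexes of finite Tor-dimension embed fully faithfully, compatibly with $f^*$, $f_!$ and tensor products.
\end{thm}
\begin{proof}
The isomorphism $\bF_p\cong\rho(\Lambda)$ gives a map $\lambda(M)\to\rho(M)$. We claim that it is an isomorphism if either side is bounded. Filtering $\Lambda$ by powers of $p$ shows that $M$ is a finite extension of copies of $\lambda(M)$, and also of copies of $\rho(M)$. So $\lambda$ is conservative, and in our situation $M$ is bounded. Then $\lambda(M)$ is bounded above and $\rho(M)$ is bounded below, so the cone is bounded on one side. It is also $2$-periodic, being the tensor product of $M$ with the complex $\cdots\xrightarrow{p}\Lambda\xrightarrow{p^{n-1}}\Lambda\xrightarrow{p}\cdots$. Hence it vanishes.

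We have $\rho f_*=f_*\rho$ and $\rho\RHom_\Lambda(K,N)=\RHom(\lambda K,\rho N)$. Let $N$ be adelic, and let $K$ be an adelic complex, an inverse image of one, or a tensor product of two. By the claim and Theorem~\ref{thmA}, the complexes $f_*N$ and $\RHom_\Lambda(K,N)$ are adelic, and their formation commutes with $\lambda$.

Consequently $\bD$, $f^*=\bD\bD f^{-1}$ and $\hot=\bD\bD\otimes^L_\Lambda$ preserve adelic complexes and commute with $\lambda$. The biduality map, the map $f_*\bD\to\bD f_*$ for proper $f$, and the proper base change map become isomorphisms after applying $\lambda$. So they are isomorphisms. The same holds for $i_*i^!\to\Gamma_Z$. The remaining assertions follow from these as they did for $\bF_p$, and full faithfulness follows from Construction~\ref{constr:finitary}.
\end{proof}

\end{document}
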